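\documentclass[12pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\tri}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\wt}{\widetilde}
\newcommand{\poly}{\mathrm{poly}}
\DeclareMathOperator{\area}{area}

\title{The Thurston norm via short triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Thurston norm of a hyperbolic 3--manifold of finite volume is approximated to within a factor $1+\varepsilon$ by a linear program. This program is constructed from an arbitrary triangulation and the holonomy, in time polynomial in their size and in $1/\varepsilon$. It follows that the norm of a class can be computed exactly in time polynomial in the input and in the value of the norm. For bounded first Betti number, there is a similar bound for the whole unit ball. As an application, the genus of a hyperbolic knot is computed from its hyperbolic structure in time polynomial in the size of that structure and the crossing number.
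\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Mbar$ be a compact, connected, orientable 3--manifold whose interior $M$ has a complete hyperbolic structure of finite volume, and denote the Thurston norm on $H_2(\Mbar,\partial\Mbar;\RR)$ by $x$. For cusped $M$, Cooper, Tillmann and Worden \cite[Theorem 1]{CTW} gave an algorithm that determines the unit ball of $x$ from a $0$--efficient ideal triangulation. Like the earlier algorithms of Tollefson and Wang \cite{TW} and of Cooper and Tillmann \cite{CT}, it enumerates vertices of a polytope of normal surfaces, and only exponential bounds are available for their number. The aim of this paper is to replace the enumeration by linear programming, and so to obtain a polynomial running time.

Let $\tri$ be any triangulation of $\Mbar$, or any ideal triangulation of $M$, with $t$ tetrahedra. The faces not dual to a chosen maximal tree in the dual graph give generators of $\pi_1(M)$. We say that the hyperbolic structure is \textbf{given with size $L\ge1$} if the holonomies of these generators are given by matrices in $\mathrm{SL}_2(\CC)$ whose entries have absolute value at most $2^L$ and can be computed to $k$ binary places in time polynomial in $k$, $t$ and $L$. A \textbf{cycle} is a linear combination $z$ of oriented faces of $\tri$ that is closed relative to $\partial\Mbar$. We write $x(z)$ for the norm of its class and, if $z$ is integral, $\langle z\rangle$ for the total number of digits in its coefficients.

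There are two steps. In Section~\ref{sec:short} we spread polynomially many points over $M$ and find all geodesic segments of length at most $R$ between them, except deep in the thin part. The time taken is polynomial in $t$, $L$ and $e^R$. This uses a folding procedure whose correctness follows from a degree argument, so no assumption is made on $\tri$ or on the injectivity radius. In Section~\ref{sec:lp} we show that the triangles spanned by these segments compute the Thurston norm with relative error $O(e^{-R/2})$. Both the cost and the accuracy are exponential in $R$, so $R$ can be taken logarithmic. Section~\ref{sec:algorithm} deduces the main theorem.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given $\tri$ and the hyperbolic structure with size $L$, does the following.
\begin{enumerate}
\item[(a)] For an integral cycle $z$ and $0<\varepsilon\le1$, it finds $q\in\mathbb{Q}$ with $x(z)\le q\le(1+\varepsilon)x(z)$, in time polynomial in $t$, $L$, $\langle z\rangle$ and $1/\varepsilon$.
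\item[(b)] It computes $x(z)$ exactly, in time polynomial in $t$, $L$, $\langle z\rangle$ and $x(z)$.
\item[(c)] It determines the facets of the unit ball of $x$, in time polynomial in $t$, $L$ and $(2^bm)^b$. Here $b=b_1(M)$, and $m$ is the least positive integer such that the integral classes of norm at most $m$ span $H_2(\Mbar,\partial\Mbar;\RR)$.
\end{enumerate}
For fixed $b$, the unit ball, with its vertices and face lattice, is therefore found in time polynomial in $t$, $L$ and $m$.
\end{theorem}

The polynomials are universal. The manifold may be closed or cusped, $\tri$ need not be $0$--efficient, and the case $b_1(M)=1$, which needs a separate argument in \cite{CTW}, is no longer special.

The best earlier complexity bounds that we know are non-deterministic. Lackenby \cite{La1} showed that deciding the norm of a class is in NP. Lackenby and Yazdi \cite{LY} showed that finding the unit ball is in FNP when $b_1$ is bounded and a basis is given in unary. Their results hold for all compact orientable 3--manifolds; see also \cite{La2} for recent work on hierarchies. With unary input, $x(z)$ and $m$ are polynomially bounded. So for manifolds given with their hyperbolic structure, Theorem~\ref{thm:main} places both problems, with unary input, in deterministic polynomial time.

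Several of the ideas used here are due to others. The link between the Thurston norm and singular chains is Gabai's theorem \cite{Gab}. The error estimate is a quantitative form of Thurston's smearing \cite[Chapter 6]{Th1}. Linear programs for two-dimensional $\ell^1$--invariants go back to Calegari's work on free groups \cite{Cal}; see also \cite{HL}. The folding procedure is modelled on that of Stallings \cite{Sta}. Short group elements are usually found by tiling with a Dirichlet domain \cite{HW}. For surfaces such a domain can be found in polynomial time \cite{DKPT}, but we do not assume that one is known.

Section~\ref{sec:applications} contains two applications. In the first, the input is purely combinatorial. An ideal triangulation is \textbf{geometric} if the complete structure is realised by positively oriented ideal tetrahedra. A recent preprint of Ge \cite{Ge}, which we do not use, shows that every cusped $M$ has one.

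\begin{corollary}\label{cor:geometric}
Suppose $\tri$ is a geometric ideal triangulation whose dihedral angles are all at least $2^{-L}$. Then Theorem~\ref{thm:main} holds with only $\tri$ and $L$ given in place of the hyperbolic structure.
\end{corollary}

\begin{corollary}\label{cor:links}
Suppose $M$ is the complement of a hyperbolic link in $S^3$ with crossing number $c$, given as in Theorem~\ref{thm:main} or Corollary~\ref{cor:geometric}. If the number of components is fixed, then the unit ball of $x$ is computed in time polynomial in $t$, $L$ and $c$. In particular, so is the genus of a hyperbolic knot.
\end{corollary}

These results do not show that the Thurston norm can be computed in polynomial time from a triangulation alone. The hyperbolic structure is part of the input to Theorem~\ref{thm:main}, and the exact algorithm is polynomial in $x(z)$, not in $\log x(z)$. The exponents are also large, and no claim is made for practical efficiency.

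\section{Short segments in a triangulated hyperbolic manifold}\label{sec:short}

Write $M=\HH^3/\Gamma$, use the upper half-space model with base point $o=(0,0,1)$, and fix an integer $R\ge8$. In this section and the next, \emph{polynomial} and $\poly$ mean bounded by a universal polynomial in $t$, $L$ and $e^R$. The letter $C$ denotes universal constants.

\subsection{The thin part}

For $y\in\HH^3$ let $\ell(y)=\min\{d(y,\gamma y):1\ne\gamma\in\Gamma\}$. Fix a Margulis constant $\mu<1$. Let $\wt Y=\{\ell<\mu\}$, and let $Y$ be its image in $M$. The components of $Y$ are tubes and cusps, $Y\neq M$, and each component of $\wt Y$ has abelian stabiliser.

Take cylindrical coordinates about a geodesic. If two points have distances $\rho,\rho'$ from it, and their axial and angular coordinates differ by $s$ and $\theta$, then their distance $d$ satisfies
\begin{equation}\label{eq:cyl}
\cosh d=\cosh(\rho-\rho')+\cosh\rho\cosh\rho'\,(\cosh s-1)+\sinh\rho\sinh\rho'\,(1-\cos\theta).
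\end{equation}

\begin{lemma}\label{lem:thin}
If $\ell(y)\le1$, then $\ell(y')\le Ce^{d(y,y')}\ell(y)^{1/2}$ for all $y'\in\HH^3$.
\end{lemma}

\begin{proof}
Let $\gamma$ realise $\eta=\ell(y)$, and put $r=d(y,y')$. If $\gamma$ is parabolic, then $\sinh\frac12d(y',\gamma y')\le e^r\sinh\frac12\eta$. Suppose $\gamma$ is loxodromic with complex length $l+i\theta$. By \eqref{eq:cyl}, a point $p$ at distance $\rho$ from the axis satisfies
\[
\sinh^2\tfrac12d(p,\gamma p)=\cosh^2\!\rho\,\sinh^2\tfrac l2+\sinh^2\!\rho\,\sin^2\tfrac\theta2 .
\]
If $y$ has distance at least $1$ from the axis, this gives $\sinh\frac12d(y',\gamma y')\le2e^r\sinh\frac12\eta$. Otherwise, use Dirichlet's theorem to choose $1\le k\le\lceil\eta^{-1/2}\rceil$ with $k\theta$ within $2\pi\eta^{1/2}$ of $2\pi\ZZ$. Since $kl\le2\eta^{1/2}$, the same formula for $\gamma^k$ gives $d(y',\gamma^ky')\le Ce^r\eta^{1/2}$.
\end{proof}

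We may therefore fix a rational number $0<\delta<\mu$ with $1/\delta\le Ce^{4R}$ such that
\begin{equation}\label{eq:deep}
\ell(y)\le\delta\quad\Longrightarrow\quad\text{the ball of radius $2R+3$ about $y$ lies in $\wt Y$.}
\end{equation}

\subsection{A fine triangulation}

Attach the collar $\partial\Mbar\times[0,\infty)$ to $\Mbar$ and identify the result with $M$. The second coordinate on the collar is called the \textbf{level}. A tilde denotes the preimage in the universal cover.

\begin{lemma}\label{lem:fine}
There are a simplicial triangulation $Z$ of $M$, finite subcomplexes $Z_0\subset Z_1$ obtained by cutting off the collar at levels $s_0<s_1$, and a map $f\colon Z\to M$ properly homotopic to the identity, whose equivariant lift $f\colon\wt Z\to\HH^3$ has the following properties.
\begin{enumerate}
\item The image of each simplex has diameter at most $1$.
\item At all points of level at least $s_0$ we have $\ell\circ f\le\delta$.
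\item The image of $\wt Z\setminus\wt Z_1$ has distance more than $2R+2$ from $f(\wt Z_0)$.
\item On $\wt Z_1$ we have $\ell\circ f\ge2^{-\poly}$, and each loxodromic element of $\Gamma$ has translation length at least $2^{-\poly}$.
\end{enumerate}
The complex $Z_1$ subdivides $\tri$ (truncated, if it is ideal) together with part of the collar. It can be constructed in polynomial time, and the images of its vertices can be computed to polynomially many binary places in polynomial time.
\end{lemma}

If $M$ is closed, then $Z_0=Z_1=Z$ and all statements about the collar are vacuous.

\begin{proof}
Truncate $\tri$ if it is ideal, and subdivide barycentrically twice. Gluing the tetrahedra of $\tri$ along the maximal tree gives a fundamental domain whose face pairings are the given generators. Choose a lift of each vertex in this domain, send it to $o$, and extend equivariantly. Any other lift in the domain differs from the chosen one by a word of length $O(t)$. So the ends of each edge are sent to points at distance at most $D=O(tL)$.

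Each component of the preimage of $\partial\Mbar$ is stabilised by a parabolic group, with fixed point $\xi$ say. For a vertex $v$ of this component and an integer $s\geq0$, send $(v,s)$ to the point at distance $s$ from $f(v)$ on the ray to $\xi$. Order the vertices of the quotient, use the order to triangulate the prisms of the collar, and define $f$ on each simplex by iterated geodesic coning. By convexity of the distance function, all edges have length at most $D+1$, and $f$ is $O(D)$--Lipschitz on each simplex with its standard metric. Let $Z$ be the edgewise subdivision \cite{EG} in which each edge is cut into $O(D)$ parts, chosen so that (1) holds.

Put $\xi=\infty$. The boundary torus has $O(t)$ vertices. Hence the heights of their images have ratios at most $e^{O(tD)}$, and a non-trivial element of the parabolic group moves one of these images a distance $O(tD)$. Horoballs are convex, so points of level at least $s$ are sent to at least $e^s$ times the least of these heights. They are therefore moved at most $e^{O(tD)-s}$ by this parabolic element. This gives (2) for a polynomial $s_0$, and shows that levels at least $s_0$ are mapped to cusp components of $Y$. It also shows that $f$, and the geodesic homotopy from $f$ to the identity, are proper.

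In particular $f$ is onto. So $f(Z_0)$ contains a point outside $Y$, as well as every closed geodesic shorter than $\mu$. Its diameter is polynomial, so Lemma~\ref{lem:thin} gives $\ell\ge2^{-\poly}$ on its $(2R+3)$--neighbourhood. This bounds translation lengths from below. Choose a polynomial $s_1$ beyond which $\ell\circ f$ is smaller than this bound; then (3) holds. Lemma~\ref{lem:thin} applied to $f(Z_1)$ gives the rest of (4). The images of vertices are given by explicit formulas in the generators and the points $\xi$.
\end{proof}

Let $V$ be the vertex set of $\wt Z$, on which $\Gamma$ acts freely. For $u,v\in V$ we write $d(u,v)$ for $d(f(u),f(v))$ and $\ell(u)$ for $\ell(f(u))$. Since $f$ is proper and onto, each bounded subset of $\HH^3$ contains the images of only finitely many vertices, and every point is within distance $1$ of $f(V)$. Let $N$ be the number of vertices of $Z_1$. We choose a lift of each whose image is at polynomial distance from $o$, and record other vertices as translates of these.

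All computations in $\Gamma$ are numerical. The elements that we store move $o$ a polynomial distance, so their entries are at most $2^{\poly}$. Each is obtained from earlier ones by polynomially many multiplications and inversions, or by Lemma~\ref{lem:lattice} below, and this loses polynomially many bits of precision. There are polynomially many steps, so a polynomial working precision suffices throughout. By Lemma~\ref{lem:fine}(4), equality of group elements is decided correctly at this precision. Inequalities are only tested with slack: a test for $d(u,v)\le R$ accepts every pair satisfying it, and rejects every pair with $d(u,v)>R+1$.

\subsection{Abelian subgroups}

A vertex in the thin part may have exponentially many translates nearby. They are handled by lattice reduction.

\begin{lemma}\label{lem:lattice}
Let $B<\Gamma$ be an abelian subgroup given by polynomially many generators, and let $u,w$ be vertices of $\wt Z_1$. Suppose that the generators move $o$ a polynomial distance, and that $f(u)$ and $f(w)$ are at polynomial distance from $o$. In polynomial time one can either certify that $\ell(u)\le\delta$, or list a subset of $Bw$ that contains all vertices of $Bw$ within distance $R$ of $u$, and none further than $R+1$.
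\end{lemma}

\begin{proof}
Assume $B$ is non-trivial. By Lemma~\ref{lem:fine}(4), traces tell us whether $B$ is parabolic or loxodromic. After conjugating by a matrix with entries at most $2^{\poly}$, it consists of the maps $\zeta\mapsto\zeta+\lambda$, respectively $\zeta\mapsto e^\lambda\zeta$, for $\lambda$ in a discrete subgroup $\Lambda\subset\CC$. In the second case we include $2\pi i$ in $\Lambda$.

We have generators of $\Lambda$ of length at most $2^{\poly}$, and non-zero elements have length at least $2^{-\poly}$. Choose a maximal independent set of generators. The other generators are rational combinations of these with denominators at most $2^{\poly}$, and continued fractions recover the coefficients exactly. Integer linear algebra and Gauss reduction then give a reduced basis of $\Lambda$.

In the parabolic case let $1/a$ be the height of $f(u)$. In the loxodromic case let $a=\cosh\rho$, where $\rho$ is the distance from $f(u)$ to the axis. The element with parameter $\lambda$ moves $f(u)$ at most $a|\lambda|$. So if a shortest non-zero $\lambda\in\Lambda$ has $a|\lambda|\le\delta$, then $\ell(u)\le\delta$. (In the loxodromic case $|\lambda|<2\pi$, so the element is non-trivial.) Allowing for slack, we may otherwise assume that $a|\lambda|\ge\delta/2$ for all non-zero $\lambda\in\Lambda$.

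Each $\gamma\in B$ with $d(u,\gamma w)\le R$ has a parameter in a disc of radius $Ce^R/a$, centred at the difference of the horizontal, respectively cylindrical, coordinates of $f(u)$ and $f(w)$. In the parabolic case this follows from the distance formula in the upper half-space. In the loxodromic case \eqref{eq:cyl} gives $|\rho-\rho'|\le R$ and then $|s|\le Ce^R/a$. It also gives $|\theta|\le Ce^R/a$ if $\rho\ge R+1$, where $\theta\in[-\pi,\pi]$. If $\rho<R+1$, this last bound is trivial and the angular coordinate can be ignored.

The disc contains $O(e^{2R}/\delta^2)$ points of $\Lambda$. List them using the reduced basis, and test each one.
\end{proof}

\subsection{Folding}

The map $f$ may be far from injective, so vertices with nearby images may be far apart in $\wt Z$. The next lemma shows that all such pairs can nevertheless be reached by composing short segments.

\begin{lemma}\label{lem:degree}
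Let $\sim$ be a reflexive, symmetric relation on $V$ that holds for the ends of every edge of $\wt Z$, and suppose that
\begin{equation}\label{eq:trans}
u\sim v,\quad v\sim w,\quad d(u,w)\le R\quad\Longrightarrow\quad u\sim w .
\end{equation}
Then $u\sim w$ whenever $d(u,w)\le R$.
\end{lemma}

\begin{proof}
For $y\in\HH^3$, let $V_y$ be the finite set of vertices with image within distance $R/2$ of $y$. By \eqref{eq:trans}, $\sim$ is an equivalence relation on $V_y$. It suffices to show that there is only one class.

For a class $c$, let $Z_c$ be the sum of the coherently oriented tetrahedra of $\wt Z$ with all four vertices in $c$. A triangle of $\partial Z_c$ is a face of a tetrahedron whose fourth vertex is outside $V_y$. So $f(\partial Z_c)$ misses the open ball $U_y$ of radius $R/2-1$ about $y$, and $f(Z_c)$ has the same local degree at all points of $U_y$. Denote this degree by $n(v,y)$, for any $v\in c$. Each tetrahedron whose image contains $y$ belongs to exactly one $Z_c$, and $f\colon\wt Z\to\HH^3$ is proper of degree one. Hence the degrees of the classes in $V_y$ sum to $1$.

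Suppose $d(y,y')\le1$ and $v\in V_y\cap V_{y'}$. Both $n(v,y)$ and $n(v,y')$ can be computed at $y\in U_y\cap U_{y'}$. The tetrahedra whose images contain $y$ have their vertices in $V_y\cap V_{y'}$, and in both computations we count those whose vertices are related to $v$. So $n(v,y)=n(v,y')$. As balls are connected, $n(v,y)$ depends only on $v$.

Adjacent vertices $v,v'$ lie in the same class of $V_{f(v)}$, so they give the same value. Since $\wt Z$ is connected, $n(v,y)$ is a constant integer $n$. The number of classes in $V_y$, multiplied by $n$, equals $1$. So there is exactly one class.
\end{proof}

\begin{proposition}\label{prop:graph}
In polynomial time one can find a $\Gamma$--invariant graph $E$ with vertex set $V$, and a $\Gamma$--invariant set of \textbf{marked} vertices, such that:
\begin{enumerate}
\item each marked vertex $v$ has $\ell(v)\le\delta$, and all vertices of level at least $s_0$ are marked;
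\item $E$ is obtained from the $1$--skeleton of $\wt Z$ by adding polynomially many orbits of edges between vertices of $\wt Z_1$, and $d(u,w)\le R+1$ for each edge $uw$;
\item each unmarked vertex $u$ is joined to every vertex $w\ne u$ with $d(u,w)\le R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Begin with the $1$--skeleton of $\wt Z$, and mark the vertices of level at least $s_0$. All changes below are made equivariantly and preserve (1) and the length bound in (2).

A \textbf{cluster} is a component of the subgraph of $E$ induced on the marked vertices. By \eqref{eq:deep}, a cluster is mapped into a single component of $\wt Y$, so its stabiliser $B$ is abelian. Its intersection with $\wt Z_1$ is connected, because each component of $\partial\wt Z_1$ is connected and marked. This intersection consists of at most $N$ orbits of $B$. A spanning tree of its quotient graph gives representatives of these orbits and generators of $B$, to which Lemma~\ref{lem:lattice} applies.

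Choose an integer $Q=O(e^{2R}\delta^{-3})$ such that among any $Q+1$ points in a ball of radius $R+1$, two are within distance $\delta$. Apply the following rules until nothing changes. Edges are added one orbit at a time, and (R1) always takes priority.
\begin{enumerate}
\item[(R1)] If an unmarked vertex $u$ has more than $Q$ neighbours in one $\Gamma$--orbit, mark $u$.
\item[(R2)] If $u,v,w$ is a path in $E$ with at least one unmarked vertex, $u\neq w$, and the test $d(u,w)\le R$ accepts, join $u$ to $w$.
\item[(R3)] If an unmarked vertex $u$ has a marked neighbour $v$, apply Lemma~\ref{lem:lattice} to $u$ and each $B$--orbit in $\wt Z_1$ of the cluster of $v$. Mark $u$ if $\ell(u)\le\delta$ is certified. Otherwise join $u$ to the listed vertices.
\end{enumerate}
Rule (R1) preserves (1). Indeed, if the neighbours are $\gamma_iw$, then the points $\gamma_i^{-1}f(u)$ lie within distance $R+1$ of $f(w)$, so two of them are within distance $\delta$. By Lemma~\ref{lem:fine}(3), the rules involve only vertices of $\wt Z_1$.

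At most $N$ orbits become marked. Each new edge either has an unmarked end or joins two neighbours of an unmarked vertex. By (R1), an unmarked vertex has at most $NQ$ neighbours just before an orbit of edges is added, and at most $NQ+2$ just after. Edges are never removed, so at most $N(NQ+3)^2$ orbits of edges are added in all. Each search for an applicable rule takes polynomial time. Hence so does the whole procedure.

At the end, write $u\sim w$ if $u$ and $w$ are equal, adjacent in $E$, or in the same cluster. We check \eqref{eq:trans} for distinct $u,v,w$. If all three are marked, then they lie in one cluster. If $v$ is unmarked, then $u,v,w$ is a path, and (R2) has joined $u$ to $w$. Otherwise we may assume by symmetry that $v$ is marked and $u$ is not, so that $uv$ is an edge. Then $w$ is adjacent to $v$ or lies in its cluster, and (R2) or (R3) has joined $u$ to $w$. Lemma~\ref{lem:degree} now gives (3).
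\end{proof}

\section{Euler characteristic and short triangles}\label{sec:lp}

We now define the linear program and compare its value with the Thurston norm.

\subsection{The linear program}

Let $K$ be the simplicial complex with vertex set $V$ whose simplices are
\begin{itemize}
\item the subsets of $\{u\}\cup\{\text{neighbours of $u$ in $E$}\}$, for $u$ unmarked, and
\item the sets of marked vertices of diameter at most $R$.
\end{itemize}
Let $A$ be the subcomplex of simplices all of whose vertices are marked. Proposition~\ref{prop:graph} and \eqref{eq:deep} give three properties.
\begin{enumerate}
\item[(K1)] Every subset of $V$ of diameter at most $R$ spans a simplex. In particular, $\wt Z\subset K$.
\item[(K2)] Every simplex has diameter at most $2R+2$. So the convex hull of the image of the vertices of a simplex of $A$ lies in $\wt Y$.
\item[(K3)] The simplices of dimension at most $3$ outside $A$ form polynomially many orbits. These orbits and their incidences can be listed in polynomial time.
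\end{enumerate}
As $\Gamma$ is torsion-free, it acts freely on the simplices of $K$. Let $C_*$ be the quotient by $\Gamma$ of the real simplicial chain complex of $(K,A)$. It has one basis element for each orbit of simplices outside $A$, and we give it the corresponding $\ell^1$--norm.

A cycle $z$ extends along the collar, by $\partial z\times[0,\infty)$, to a locally finite simplicial cycle of $Z$, also denoted $z$. Its part outside $Z_0$ lifts to $A$. So it defines a cycle $\hat z\in C_2$, depending linearly on $z$. Put
\begin{equation}\label{eq:lp}
\nu_R(z)=\tfrac12\min\{\|\hat z+\partial c\|_1 : c\in C_3\}.
\end{equation}
By (K3), this is a linear program of polynomial size with integer coefficients.

\begin{theorem}\label{thm:lp}
For every real cycle $z$,
\[
x(z)\;\le\;\nu_R(z)\;\le\;\frac{x(z)}{1-3e^{-(R-4)/2}} .
\]
\end{theorem}

The two inequalities are proved in the next two subsections.

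\subsection{The lower bound}

We use two results.

\begin{theorem}[Gabai {\cite[Corollary 6.18]{Gab}}]\label{thm:gabai}
For a compact oriented 3--manifold $\Mbar$, the Gromov norm on $H_2(\Mbar,\partial\Mbar;\RR)$ is twice the Thurston norm.
\end{theorem}

\begin{theorem}[{\cite[Theorem 2]{BBFIPP}, \cite{KK}}]\label{thm:amenable}
Let $(X,X')$ be a pair of countable CW--complexes such that each component of $X'$ has amenable fundamental group. Then the map $H^n_b(X,X')\to H^n_b(X)$ on real bounded cohomology is an isometric isomorphism for $n\ge2$.
\end{theorem}

Let $Y_0$ be the union of the cusp components of $Y$, so that $(M,Y_0)\simeq(\Mbar,\partial\Mbar)$. Theorem~\ref{thm:amenable}, applied to $Y$ and to $Y_0$, shows that $H_b^2(M,Y)\to H_b^2(M,Y_0)$ is an isometric isomorphism. The Gromov norm of a class is the supremum of its pairings with bounded classes of norm at most one \cite{Gro}. Hence $H_2(M,Y_0;\RR)\to H_2(M,Y;\RR)$ preserves the Gromov norm. By Theorem~\ref{thm:gabai}, the image of $[z]$ in $H_2(M,Y;\RR)$ has Gromov norm $2x(z)$.

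Send an oriented simplex of $K$ to the signed average, over all orderings of its vertices, of the straight singular simplices on their images. By (K2), this defines a chain map from $C_*$ to the singular chain complex of $(M,Y)$, and it does not increase norms. The image of $\hat z$ is homologous to $f(z\cap Z_0)$ by the geodesic homotopy, under which the boundary stays in $Y$ by \eqref{eq:deep}. So the image of any $\hat z+\partial c$ represents the image of $[z]$. Therefore $2x(z)\le\|\hat z+\partial c\|_1$, and $x(z)\le\nu_R(z)$.

\subsection{The upper bound}

Both $x$ and $\nu_R$ are seminorms on the space of cycles, so we may assume that $z$ is integral. By linear programming duality, $2\nu_R(z)=\omega(\hat z)$ for some $\Gamma$--invariant simplicial $2$--cocycle $\omega$ on $K$ that vanishes on $A$ and satisfies $\|\omega\|_\infty\le1$. We turn $\omega$ into a differential form, and average it over large triangles in a norm-minimising surface.

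Since $\omega$ is a cocycle, each simplex of $K$ carries a unique constant $2$--form whose integral over every oriented $2$--face is the value of $\omega$. These forms agree on common faces. They define a closed form $W$ on $|K|$ that vanishes on $|A|$. If $a_0,a_1,a_2$ lie in one simplex, then the integral of $W$ over the affine triangle $[a_0,a_1,a_2]$ is an affine function of each $a_i$. When all $a_i$ are vertices it is $0$ or a value of $\omega$. Hence
\begin{equation}\label{eq:affine}
\Big|\int_{[a_0,a_1,a_2]}W\,\Big|\le1 .
\end{equation}

Choose a smooth equivariant partition of unity $\{\psi_v\}_{v\in V}$ on $\HH^3$, with $\psi_v$ supported within distance $2$ of $f(v)$. Define $\Psi\colon\HH^3\to|K|$ by $\Psi(y)=\sum\psi_v(y)v$. If $X\subset\HH^3$ has diameter at most $R-4$, then by (K1) the vertices with image within distance $2$ of $X$ span a simplex $\sigma(X)$. This simplex contains $\Psi(X)$.

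The form $\Omega=\Psi^*W$ is smooth, closed and $\Gamma$--invariant. It vanishes at distance more than $2$ from the unmarked vertices, so it descends to a compactly supported form on $M$. Both the inclusion $\wt Z\to|K|$ and $\Psi\circ f$ send each simplex $\tau$ of $\wt Z$ into $\sigma(f(\tau))$, and this lies in $A$ for all but finitely many orbits of $\tau$. Stokes' theorem, applied to the linear homotopy between the two maps, gives
\begin{equation}\label{eq:pair}
\omega(\hat z)=\int_{f(z)}\Omega .
\end{equation}

Represent $[z]$ by a norm-minimising embedded surface with no homologically trivial components. Its components are incompressible and $\partial$--incompressible, and have negative Euler characteristic. Each is therefore properly homotopic to a pleated surface \cite[\S8.8]{Th1}, \cite{CEG}: one straightens an ideal triangulation, spun about a curve with loxodromic holonomy if the component is closed. Thus the interior $S$ of a component has a complete hyperbolic metric of area $2\pi|\chi(S)|$, and its inclusion is properly homotopic to a proper $1$--Lipschitz map $F\colon S\to M$. By \eqref{eq:pair}, $\omega(\hat z)$ is the sum of the integrals $\int_SF^*\Omega$.

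\begin{lemma}\label{lem:smear}
Let $\Delta\subset\HH^2$ be an equilateral triangle with sides of length $R-4$. Then
\[
\Big|\int_SF^*\Omega\,\Big|\le\frac{\area(S)}{\area(\Delta)} .
\]
\end{lemma}

\begin{proof}
Write $S=G\backslash\HH^2$. Lift $F$ to $\wt F\colon\HH^2\to\HH^3$, and put $\Phi=\Psi\circ\wt F$. Let $e\subset\HH^2$ be an oriented geodesic segment of length $R-4$. The path $\Phi(e)$, followed by the affine segment back to its starting point, is a loop in the simplex $\sigma(\wt F(e))$. Let $\beta(e)$ be the integral along this loop of a primitive of $W$ on that simplex.

The number $\beta(e)$ does not depend on the primitive, and is unchanged if a larger simplex is used. It is $G$--invariant and changes sign when $e$ is reversed. It is continuous in $e$, and vanishes unless $\wt F(e)$ comes within distance $2$ of an unmarked vertex. Since $F$ is proper, $\beta$ has compact support modulo $G$.

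Let $e_1,e_2,e_3$ be the oriented sides of $\Delta$, and let $g\in\mathrm{PSL}_2(\RR)$. As $\wt F$ is $1$--Lipschitz, $\Phi(g\Delta)$ lies in the simplex $\sigma(\wt F(g\Delta))$. Stokes' theorem in this simplex and \eqref{eq:affine} give
\begin{equation}\label{eq:stokes}
\Big|\int_{g\Delta}\wt F^*\Omega-\sum_{i=1}^3\beta(ge_i)\Big|\le1 .
\end{equation}

Average over $g\in G\backslash\mathrm{PSL}_2(\RR)$ with respect to the invariant probability measure. Right multiplication by the half-turn about the midpoint of $e_i$ preserves the measure and changes the sign of $\beta(ge_i)$. So each $\beta(ge_i)$ has average zero. For fixed $p\in\Delta$, the point $gp$ is uniformly distributed on $S$. By Fubini's theorem, the integral in \eqref{eq:stokes} therefore has average $\frac{\area(\Delta)}{\area(S)}\int_SF^*\Omega$. The lemma follows.
\end{proof}

The angle $\alpha$ of $\Delta$ satisfies $2\sin\frac\alpha2\,\cosh\frac{R-4}2=1$. Hence $\alpha\le\pi\sin\frac\alpha2\le\pi e^{-(R-4)/2}$, and
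\[
\area(\Delta)=\pi-3\alpha\ge\pi\big(1-3e^{-(R-4)/2}\big).
\]
Summing Lemma~\ref{lem:smear} over the components gives $2\nu_R(z)\le2\pi x(z)/\area(\Delta)$. This completes the proof of Theorem~\ref{thm:lp}. \qed

\section{The algorithm}\label{sec:algorithm}

We use the polynomial-time solvability of linear programs \cite{GLS}, and the following result.

\begin{theorem}[Thurston \cite{Th2}]\label{thm:thurston}
For hyperbolic $M$, $x$ is a norm that takes integer values on integral classes. The unit ball of the dual norm is a polytope whose vertices take integer values on integral classes.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $\varepsilon$, put $R=4+2\lceil\log(6/\varepsilon)\rceil$. Then $e^R=O(\varepsilon^{-2})$, and Theorem~\ref{thm:lp} gives
\begin{equation}\label{eq:approx}
x\le\nu_R\le(1+\varepsilon)x .
\end{equation}
Construct the program \eqref{eq:lp} using Section~\ref{sec:short}, and solve it. This proves (a).

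For (b), first apply (a) with $\varepsilon=1$ to find $q$ with $x(z)\le q\le2x(z)$. Then apply (a) with $\varepsilon=1/(q+1)$. The result lies in $[x(z),x(z)+1)$, so its integer part is $x(z)$.

For (c), assume $b\geq1$. Use Smith normal form to find integral cycles representing a basis of $H_2(\Mbar,\partial\Mbar;\ZZ)$, and regard $\nu_R$ as a norm on their span $\RR^b$.

We first improve the basis. Take $\varepsilon=1$. The unit ball of $\nu_R$ is the projection of a polyhedron with a description of polynomial size. So in polynomial time we find a Euclidean norm that agrees with $\nu_R$ up to a factor polynomial in $b$ \cite[\S4.6]{GLS}, and a basis of $\ZZ^b$ that is LLL--reduced for it. Each vector of such a basis is at most $2^{(b-1)/2}$ times as long as the longest of any $b$ independent lattice vectors \cite[Proposition 1.12]{LLL}. By \eqref{eq:approx}, we obtain a basis and an integer $m'\le2^{O(b)}m$ such that each basis element has Thurston norm at most $m'$. We use coordinates in this basis from now on.

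Let $\B^*$ be the dual unit ball. By Theorem~\ref{thm:thurston}, its vertices are integer points of $[-m',m']^b$. Each facet of $\B^*$ contains $b$ linearly independent vertices. By Cramer's rule and Hadamard's inequality, the facet is given by an inequality $e(\phi)\le h$, where $\phi\in\ZZ^b$ and $h$ is an integer with $1\le h\le h_0=(bm')^b$. Here $h=x(\phi)$.

Now take $\varepsilon=1/(2h_0)$. We claim that an integer point $e$ lies in $\B^*$ if and only if
\begin{equation}\label{eq:test}
\max\{e(\phi):\nu_R(\phi)\le1\}\le1 .
\end{equation}
If $e\in\B^*$, then \eqref{eq:test} holds because $x\le\nu_R$. If $e\notin\B^*$, then $e$ violates a facet inequality. Since $e(\phi)$ is an integer,
\[
e(\phi)\ge h+1>(1+\varepsilon)h\ge\nu_R(\phi),
\]
so \eqref{eq:test} fails. This proves the claim.

Condition \eqref{eq:test} is decided by one linear program. Test all $(2m'+1)^b$ candidates. The unit ball of $x$ is cut out by the inequalities $e(\phi)\le1$ for the accepted points $e$, and the redundant ones are removed by linear programming. Both $h_0$ and the number of candidates are polynomial in $(2^bm)^b$, which proves (c). In fixed dimension, the vertices and face lattice of a polytope are found from its facets in polynomial time.
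\end{proof}

\section{Applications}\label{sec:applications}

For a geometric triangulation, the hyperbolic structure is the solution of a convex optimisation problem. Recall that a strict angle structure assigns positive angles $\alpha,\beta,\gamma$ with sum $\pi$ to the pairs of opposite edges of each tetrahedron, with total angle $2\pi$ about each edge. Its volume is the sum of the volumes of the ideal tetrahedra with these angles.

\begin{theorem}[Casson, Rivin \cite{Riv}; see {\cite[Theorem 1.2]{FG}}]\label{thm:CR}
A strict angle structure gives the complete hyperbolic structure if and only if it is a critical point of the volume.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:geometric}]
Consider the polytope of angle structures with all angles at least $2^{-L-1}$. It contains the complete structure, together with a ball of radius $2^{-L-1}$ about it in the affine space of solutions to the angle equations. In the coordinates $\alpha,\beta$, the Hessian of the volume of one tetrahedron is the negative of
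\[
\begin{pmatrix}\cot\alpha+\cot\gamma&\cot\gamma\\ \cot\gamma&\cot\beta+\cot\gamma\end{pmatrix}.
\]
This matrix has determinant $1$ and positive trace at most $2^{L+3}$, so its eigenvalues are at least $2^{-L-3}$. By Theorem~\ref{thm:CR}, the complete structure is therefore the maximum of the volume. Moreover, any point of the polytope whose volume is within $2^{-2k-L-C}$ of the maximum is within $2^{-k}$ of the complete structure.

The volume can be evaluated to any precision in polynomial time, using the power series for the Lobachevsky function. So the ellipsoid method \cite[\S4.3]{GLS} finds the dihedral angles to $k$ binary places in time polynomial in $k$, $t$ and $L$. Each shape parameter has the form $e^{i\alpha}\sin\gamma/\sin\beta$. Developing the tetrahedra along the maximal tree expresses each generator as a product of $O(t)$ matrices with entries at most $2^{O(L)}$. Thus the hyperbolic structure is given with size $O(tL)$, and Theorem~\ref{thm:main} applies.
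\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:links}]
Take a diagram with $c$ crossings, and apply Seifert's algorithm to a single component. Let each Seifert disc consist of a vertical wall hanging from its circle and a horizontal floor below the diagram. The other components meet the resulting surface only where they pass under the chosen one. Its intersection with $\Mbar$ is therefore connected and has $-\chi\le c$. These surfaces, one for each component, span $H_2(\Mbar,\partial\Mbar;\RR)$. So $m\le c$, and Theorem~\ref{thm:main}(c) applies. The diagram is needed only for this estimate and is not part of the input. For a hyperbolic knot of genus $g$, a generator of $H_2(\Mbar,\partial\Mbar;\ZZ)$ has norm $2g-1$.
\end{proof}

For general $M$, the dependence on $m$ is a real restriction. Brock and Dunfield \cite{BD} constructed closed hyperbolic 3--manifolds with $b_1=1$ and injectivity radius bounded below, in which the norm of a generator grows exponentially with the volume. For such manifolds Theorem~\ref{thm:main} gives polynomial-time approximations, but not the exact value in polynomial time. The following remains open.

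\begin{question}
Given the hyperbolic structure with size $L$, can $x(z)$ be computed exactly in time polynomial in $t$, $L$ and $\langle z\rangle$? Can this be done from the triangulation alone, in time polynomial in $t$ and $\langle z\rangle$?
\end{question}

\end{document}
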